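\documentclass{amsart}

\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\bN}{\mathbb{N}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\mfS}{\mathfrak{S}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\wh}{\widehat}
\newcommand{\ol}{\overline}
\newcommand{\head}[1]{\medskip\noindent{\bf #1 }\nopagebreak}

\begin{document}

\title[Coarse medians and hierarchical hyperbolicity]{Hierarchical hyperbolicity of coarse median groups and their subgroups}
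\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which coarse median groups of finite rank have a hierarchically hyperbolic group structure inducing their median. They are exactly those in which the relation of spanning a coarse square has no long ladders. We deduce that a subgroup of a hierarchically hyperbolic group that is coarsely closed under medians is finitely generated, undistorted, and a hierarchically hyperbolic group. The subgroup is not assumed to be convex in any sense.

The two results are linked by a semisimplicity theorem: such a subgroup cannot contain three corners of a square without coarsely containing the fourth. The proofs take place in an exact median algebra, obtained from an ultrapower of the group by identifying points at finite distance.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

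\subsection{Initial context.} Let $G$ be a finitely generated group with a word metric $d$. A coarse median on $G$ is a Lipschitz map
$$\mu: G^3\to G$$
that satisfies the axioms of a median algebra up to bounded error \cite{Bow13, NWZ}. We call $(G,\mu)$ a coarse median group if in addition $\mu$ has finite rank and is equivariant up to bounded error. Hyperbolic groups, cocompactly cubulated groups, and mapping class groups are examples.

A hierarchically hyperbolic group (HHG) carries much more data: a set $\mfS$ of domains with finitely many $G$-orbits, relations of nesting and orthogonality on $\mfS$, and projections $\pi_U:G\to \cC U$ to hyperbolic spaces, all subject to the axioms of Behrstock, Hagen, and Sisto \cite{BHS17, BHS19}. See \cite{Wri} for an introduction. The two notions are related as follows \cite[Theorem 7.3]{BHS19}.

\begin{theorem}[Behrstock--Hagen--Sisto]
Every HHG is a coarse median group, with $\pi_U(\mu(x,y,z))$ uniformly close to a center of the triangle with vertices $\pi_U(x), \pi_U(y), \pi_U(z)$ for every $U\in \mfS$.
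\end{theorem}

This property determines $\mu$ up to bounded error, and we say that the HHG structure induces $\mu$. Here we address the converse problem.

\begin{question}\label{Q:groups}
Which coarse median groups have an HHG structure inducing their median?
\end{question}

There is a parallel problem for subgroups. Call $H\leq G$ submedian if $\mu(H^3)$ lies in a finite neighborhood of $H$. Hierarchically quasi-convex subgroups are submedian. So are many subgroups that are far from convex, such as the diagonal in $G\times G$.

\begin{question}\label{Q:subgroups}
Is every submedian subgroup of an HHG an HHG?
\end{question}

\subsection{New results.} We answer both questions. Say that $z$ is $D$-between $x$ and $y$ if $d(\mu(x,y,z),z)\leq D$. A $D$-square is a cyclically ordered quadruple in which each point is $D$-between its two neighbors. For $a,b\in G$, let $\delta(a,b)$ be the least $D$ such that $(1,a,c,b)$ is a $D$-square for some $c\in G$.

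\begin{definition}\label{D:ladder}
A $(D,K)$-ladder of length $n$ consists of $a_1,\ldots,a_n,b_1,\ldots,b_n\in G$ with
$$\delta(a_i,b_j)\leq D \text{ for all } i<j, \qquad \delta(a_i,b_i)\geq K \text{ for all } i.$$
We say $(G,\mu)$ has bounded ladders if there is an $n$ such that, for every $D$, there is a $K$ for which no $(D,K)$-ladder of length $n$ exists.
\end{definition}

\begin{example}\label{E:staircase}
In a hyperbolic group, $\delta(a,b)$ is small only if $a$ or $b$ is short, so one can take $n=2$. The model for a long ladder is the staircase
$$\{(s,t)\in \bZ_{\geq 0}^2 : s+t\leq nK\},$$
based at the origin, with $a_i=(iK,0)$ and $b_j=(0,(n+1-j)K)$.
\end{example}

Our first main result is that ladders are the only obstruction.

\begin{theorem}\label{T:main1}
A coarse median group $(G,\mu)$ has an HHG structure inducing $\mu$ if and only if it has bounded ladders.
\end{theorem}

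The staircase in Example \ref{E:staircase} is a median subalgebra of $\bZ^2$, so bounds on ladders do not pass to subsets that are closed under medians. The next result shows that subgroups behave differently.

\begin{theorem}\label{T:ss}
Let $H$ be a submedian subgroup of an HHG. For every $D$ there is a $D'$ such that if three vertices of a $D$-square lie in $H$, then the fourth is within $D'$ of $H$.
\end{theorem}

We think of this as semisimplicity. The subgroup may run diagonally through a product, but if it can move separately in two orthogonal directions then it contains the product of the two motions. It leads to our second main result.

\begin{theorem}\label{T:main2}
Every submedian subgroup of an HHG is finitely generated and undistorted, and has an HHG structure inducing the restriction of the ambient median.
\end{theorem}

A map is called quasimedian if it preserves medians up to bounded error.

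\begin{corollary}\label{C:examples}
Let $G$ be an HHG and let $G'$ be a coarse median group. The following subgroups of $G$, and all finite intersections of such subgroups, are undistorted HHGs.
\begin{enumerate}
\item The image of a quasimedian homomorphism $G'\to G$.
\item The subgroup on which two quasimedian homomorphisms $G\to G'$ agree. In particular, the fixed subgroup of a quasimedian automorphism of $G$.
\end{enumerate}
Moreover, if there is a quasimedian quasi-isometry $G'\to G$, then $G'$ is an HHG.
\end{corollary}

The quasimedian hypotheses cannot be dropped. Fixed subgroups of automorphisms of $F_2\times \bZ$ need not be finitely generated \cite{Fio}, and a finite extension of $\bZ^2$ need not be an HHG \cite{PS}.

\head{Previous work on Question \ref{Q:groups}.} In rank one, Bowditch showed that coarse median groups are hyperbolic \cite{Bow13}. Cashen, Chu, and Tao recently showed that a Coxeter group is an HHG exactly when it has a coarsely equivariant coarse median \cite{CCT}. For a cubulated group it suffices that the cube complex have a factor system \cite{BHS17}. Hagen and Susse gave conditions that guarantee one \cite{HS}, and Shepherd found a cocompact cube complex without one \cite{She}. There is also a combinatorial criterion for hierarchical hyperbolicity \cite{BHMS}, with a partial converse related to orthocomplemented lattices \cite{HMS}. These criteria start from a cube complex or a family of hyperbolic graphs, whereas Theorem \ref{T:main1} uses only the median.

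\head{Previous work on Question \ref{Q:subgroups}.} Hierarchically quasi-convex subgroups are hierarchically hyperbolic spaces \cite[Proposition 5.6]{BHS19}, although the inherited structure can have infinitely many orbits of domains. Without convexity, the closest results we know are the following two. Fioravanti proved that submedian subgroups of cocompactly cubulated groups are undistorted and cocompactly cubulated, and applied this to fixed subgroups \cite{Fio}. Arana-Herrera and Wright proved that fundamental groups of totally geodesic subvarieties of moduli space are HHGs \cite{AHW}. They deduce this from a decomposition into a product of diagonals that they call semisimplicity, and we use their term.

\head{Comments on the proofs.} Our domains are coarse orthogonal complements. This is modeled on the factor systems of \cite{BHS17} and their description by orthogonal complements in \cite{HS}. There are two difficulties. A coarse orthogonal complement depends on an error constant, which grows each time one takes a complement or an intersection. Also, a bound on ladders limits the length of chains of complements, but says nothing obvious about their number up to translation.

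We remove the constants by passing to an exact median algebra $M$ in Section \ref{S:algebra}. There, bounded ladders becomes a chain condition of a kind familiar in model theory \cite{PiSr}. Section \ref{S:finite} is the core of the paper, and shows that the chain condition forces finitely many orbits of complements. Sections \ref{S:HHG} and \ref{S:necessary} prove the two directions of Theorem \ref{T:main1}, and Section \ref{S:subgroups} treats subgroups.

\head{Conventions.} A group can have many inequivalent coarse medians \cite{Man}, and all our statements refer to a fixed one. For an HHG it is the induced one. We assume $G$ is infinite, as finite groups are trivial for our purposes. Replacing $\mu(x,y,z)$ with $x\mu(1,x^{-1}y,x^{-1}z)$, we assume $\mu$ is exactly equivariant. We write $C$ for its Lipschitz constant and $|g|=d(1,g)$.

\section{From a coarse median to a median algebra}\label{S:algebra}

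\subsection{The ultrapower.} Let $(G,\mu)$ be a coarse median group. Fix a non-principal ultrafilter on $\bN$, and write $X^*$ for the ultrapower of a set $X$. Functions and relations extend to ultrapowers, and first order statements transfer in both directions by \L o\'s's theorem. A set or function is internal if it is an ultraproduct of sets or functions. An element of $\bN^*$ is finite if it lies in $\bN$, and $O(1)$ denotes a finite quantity. Since balls in $G$ are finite, the elements of $G^*$ of finite length are exactly those of $G$.

We constantly use saturation: if an internal set is covered by countably many internal sets, then it is covered by finitely many of them. Equivalently, countably many internal conditions can be met simultaneously if every finite number of them can. In particular, an internal function with only finite values has a finite bound. So a quantity defined in $G$ is uniformly bounded exactly when its extension to $G^*$ is always finite.

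Let $M$ be the quotient of $G^*$ by the relation of being at finite distance. We use the same letter for a point of $G^*$ and its image, except that the image of $1$ is called $o$. Then $\mu$ makes $M$ a median algebra, on which $G^*$ acts transitively by automorphisms. The stabilizer of $o$ is $G$. By \cite[Section 4]{NWZ}, $\mu$ having finite rank is equivalent to a bound on the dimension of cubes in $M$.

A subset of $M$ is internal if it is the image of an internal subset of $G^*$. It is standard if it is the image $\wh X$ of $X^*$ for some non-empty $X\subseteq G$. Standard sets contain $o$. By saturation, $\wh X\subseteq \wh Y$ exactly when $X$ lies in a finite neighborhood of $Y$.

\subsection{Walls and gates.} We recall some facts about median algebras, see \cite{Rol}. The interval $[x,y]$ is $\mu(x,y,M)$, and a set is convex if it contains the interval between any two of its points. A wall is a partition of $M$ into two non-empty convex sets, called halfspaces. Distinct points are separated by a wall, and $\mu(x,y,z)$ is on the same side of each wall as the majority of $x,y,z$. So median identities can be checked in $\{0,1\}$.

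A wall cuts $A$ if it separates two points of $A$. We write $\cW(A)$ for the set of such walls, and $\cW(x,y)=\cW(\{x,y\})$. Two walls cross if all four intersections of their halfspaces are non-empty. Two sets of walls are orthogonal, written $\perp$, if each wall of one crosses each wall of the other.

A gate map to a convex set $A$ is a map $\g_A:M\to A$ such that no wall of $\cW(x,\g_Ax)$ cuts $A$. If it exists it is unique, and
$$\cW(\g_Ax,\g_Ay)=\cW(x,y)\cap \cW(A).$$
If $B$ is convex then so is $\g_A(B)$, and $\g_A(B)=A\cap B$ when $A$ meets $B$. The gate map to $[x,y]$ is $\mu(x,y,\cdot)$.

\begin{lemma}\label{L:gate}
Let $A\subseteq M$ be convex and the image of a non-empty internal set $Y$. Then $A$ has a gate map, induced by an internal map $G^*\to Y$. If $Y=X^*$, this can be taken to be the extension of a map $\g_X:G\to X$.
\end{lemma}

\begin{proof}
Given $x\in G^*$, choose $p_0\in Y$ minimizing
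$$\varphi(p)=\max_{a\in Y} d(p,\mu(x,p,a)).$$
The maximum exists because these distances are at most $Cd(x,p)$ plus a constant. It suffices to show that $R=\varphi(p_0)$ is finite.

Suppose not. Given $p_k$, let $a_k$ realize $\varphi(p_k)$, and use convexity to choose $p_{k+1}\in Y$ equal in $M$ to $\mu(x,p_k,a_k)$. Then $p_{k+1}\in [x,p_k]$, so $p_j\in [p_i,p_k]$ for $i<j<k$ and $p_k=\mu(x,p_0,p_k)$ in $M$. Thus
$$d(p_k,p_{k+1})\geq R-O(1) \quad\text{and}\quad d(p_0,p_k)\leq R+O(1).$$
In the asymptotic cone with scale $R$ and base point $p_0$ we get a bounded, infinite, monotone sequence with steps of length at least $1$. Since the rank is finite, the cone has a bi-Lipschitz equivalent median metric inducing the limiting median \cite[Section 6]{Bow18}. In that metric distances add along monotone sequences, which is a contradiction.
\end{proof}

In particular, a non-empty intersection of finitely many internal convex sets is internal.

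\subsection{Squares.} A square in $M$ is a cyclically ordered quadruple $(x,y,y',x')$ in which each point lies in the interval between its neighbors. Equivalently, $\cW(x,y)=\cW(x',y')$ and this set is disjoint from $\cW(x,x')$. Then $\cW(x,y)\perp \cW(x,x')$, and any three vertices determine the fourth. A quadruple in $G^*$ maps to a square exactly when it is a $D$-square for some finite $D$.

We define the straightening of any quadruple $(x,y,y',x')$ to be $(u,v,v',u')$, where
$$u=\mu(x',x,y),\quad v'=\mu(y,y',x'),\quad v=\mu(u,v',y),\quad u'=\mu(u,v',x').$$
Checking in $\{0,1\}$ shows that, in $M$, the straightening is a square with $u,v\in [x,y]$, and that a square is its own straightening.

For $p\in M$ and $S\subseteq M$, define the orthogonal complement
$$S^\perp_p=\{z\in M : \cW(p,z)\perp \cW(p,s) \text{ for all } s\in S\}.$$
This is a convex set containing $p$, whose walls are orthogonal to $\cW(S\cup\{p\})$.

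\begin{lemma}\label{L:square}
The following hold in $M$.
\begin{enumerate}
\item If $S$ is finite, $p\in S$, and $\cW(x,y)\perp \cW(S)$, then there is a square $(x,y,y',x')$ with $x',y'\in S^\perp_p$.
\item If $\cW(p,a)\perp \cW(p,b)$, then there is a square $(p,a,c,b)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The pairs $(h,k)$ of halfspaces bounded by walls of $\cW(S)$ and $\cW(x,y)$ respectively form a compact subset of $2^M\times 2^M$. It is covered by the open sets $\{z\in h\cap k\}$, $z\in M$, so finitely many $z$ suffice. Together with $S$, $x$, and $y$, these generate a finite subalgebra. This is the vertex set of a CAT(0) cube complex whose hyperplanes are the traces of walls of $M$, and the hypothesis still holds there.

Let $Q$ be the convex hull of $S$ in this complex. Its parallel set is a convex product $Q\times Q'$, and the hyperplanes cutting $Q'$ are those that cross every hyperplane of $Q$ \cite[Section 1]{HS}. The gates of $x$ and $y$ in $\{p\}\times Q'$ give (1). For (2), take $S=\{p,a\}$, $x=p$, and $y=b$. Then $b\in \{p\}\times Q'$, and the product provides $c$.
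\end{proof}

So, for $a,b\in G^*$, we have $b\in \{a\}^\perp_o$ exactly when $\delta(a,b)$ is finite.

\subsection{Closed sets.} We call the sets $S^\perp_p$ closed. Points and $M$ itself are closed.

\begin{lemma}\label{L:closed}
Let $A$ and $B$ be closed.
\begin{enumerate}
\item For every $q\in A$ we have $A=(A^\perp_q)^\perp_q$. Hence non-empty intersections of closed sets are closed.
\item If $A$ and $B$ have gate maps, then $\g_A(B)$ is closed.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $A=S^\perp_p$. For $s\in S$ complete the square $(p,s,t_s,q)$, so that $\cW(q,t_s)=\cW(p,s)$. The sets $\cW(p,z)$ and $\cW(q,z)$ differ only by walls of $\cW(p,q)$, so $A=\{t_s\}^\perp_q$. Now (1) follows formally from the symmetry of orthogonality.

For (2), fix $p\in \g_A(B)$, set $p'=\g_Bp$, and write $B=T^\perp_{p'}$. We claim that
$$\g_A(B)=A\cap (T\cup\{p'\})^\perp_p.$$
For every $z\in \g_A(B)$, the set $\cW(z,\g_Bz)$ consists of the walls separating $A$ from $B$. So $(p,z,\g_Bz,p')$ is a square, and $z$ lies in the right side. Conversely, for $z$ in the right side, complete the square $(p,z,z',p')$. Then $z'\in B$, and no wall of $\cW(z,z')=\cW(p,p')$ cuts $A$, so $z=\g_Az'$.
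\end{proof}

Let $\cl(x,y)=(\{y\}^\perp_x)^\perp_x$ be the smallest closed set containing $x$ and $y$.

\begin{lemma}\label{L:small}
Let $A$ be closed and $x,y\in A$. Then $\cl(x,y)\neq A$ if and only if there are $u,v\in M$ such that $\cW(u,v)$ is orthogonal to $\cW(x,y)$ but not to $\cW(A)$.
\end{lemma}

\begin{proof}
We have $\cl(x,y)\neq A$ exactly when $\{y\}^\perp_x$ is strictly larger than $A^\perp_x$. In that case take $u=x$ and $v$ in the difference. Conversely, given $u$ and $v$, Lemma \ref{L:square} shows that all walls of $\cW(u,v)$ cut $\{y\}^\perp_x$, and they do not all cut $A^\perp_x$.
\end{proof}

\begin{lemma}\label{L:chain}
The following are equivalent.
\begin{enumerate}
\item $(G,\mu)$ has bounded ladders.
\item There is a bound on the length of ladders in $M$, meaning sequences $a_i,b_i\in M$ with $b_j\in \{a_i\}^\perp_o$ for $i<j$ and $b_i\notin \{a_i\}^\perp_o$.
\item There is a bound on the length of chains of closed sets.
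\end{enumerate}
\end{lemma}

\begin{proof}
By transfer and saturation, $M$ has a ladder of length $n$ exactly when, for some $D$ and all $K$, the group has a $(D,K)$-ladder of length $n$. A ladder in $M$ gives the strictly decreasing chain $\{a_1,\ldots,a_i\}^\perp_o$. Conversely, translate a chain $B_0\supsetneq \cdots \supsetneq B_n$ so that $o\in B_n$. Choose $b_i\in B_{i-1}\setminus B_i$. By Lemma \ref{L:closed} there is $a_i\in (B_i)^\perp_o$ with $b_i\notin \{a_i\}^\perp_o$, and this gives a ladder.
\end{proof}

\section{There are finitely many orbits of closed sets}\label{S:finite}

\subsection{Main result.} In this section and the next we assume that $(G,\mu)$ has bounded ladders. Let $N$ bound the number of strict inclusions in a chain of closed sets. The height of a closed set is the largest number of strict inclusions in a chain descending from it.

\begin{theorem}\label{T:finite}
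There are finitely many sets $X_1,\ldots,X_m\subseteq G$ such that the closed subsets of $M$ are exactly the translates $g\wh X_i$, $g\in G^*$. The stabilizer in $G^*$ of a closed set acts transitively on it, and every closed set containing $o$ is standard.
\end{theorem}

By the chain condition, $S^\perp_p$ does not change when $S$ is replaced with a suitable subset of at most $N$ points. So Lemma \ref{L:square} gives, for $A$ closed and $p\in A$,
\begin{equation}\label{E:perp}
\cW(x,y)\perp \cW(A) \iff \cW(x,y)\subseteq \cW(A^\perp_p).
\end{equation}
In particular $\cW(A^\perp_p)$ does not depend on $p\in A$.

\subsection{Closed sets are internal.} For a subset $S$ of $G$ or of $G^*$, let $P_D(S)$ be the set of $b$ in the same group with $\delta(s,b)\leq D$ for all $s\in S$. We first show that a single error constant describes each complement.

\begin{lemma}\label{L:internal}
If $S\subseteq G^*$ is finite, then $S^\perp_o$ is the image of $P_D(S)$ for all sufficiently large finite $D$. Hence every closed set is internal and has a gate map.
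\end{lemma}

\begin{proof}
It suffices to show that each $\{a\}^\perp_o$ is internal. Indeed, $S^\perp_o$ is then the image of an internal set $Y$, and saturation bounds $\delta$ on $S\times Y$.

Suppose $\{a\}^\perp_o$ is not internal. Let $Q_K(x,y)$ be the set of $b\in G^*$ such that $(x,y,c,b)$ is a $K$-square for some $c$. For a given finite $K$, we construct quadruples $(x_k,y_k,c_k,b_k)$ for $1\leq k\leq N+1$, starting from $(x_0,y_0)=(1,a)$, such that
\begin{enumerate}
\item[(a)] $(x_k,y_k,c_k,b_k)$ is the straightening of a quadruple that begins with $x_{k-1},y_{k-1}$, and
\item[(b)] $d(b_k,Q_K(x_{k-1},y_{k-1}))>K(1+d(x_{k-1},x_k))$.
\end{enumerate}
Assume inductively that $x_{k-1}=o$ and $y_{k-1}=a$ in $M$. The image of $Q_K(x_{k-1},y_{k-1})$ is internal, so it omits some $b\in \{a\}^\perp_o$. Choose $c$ so that $(x_{k-1},y_{k-1},c,b)$ maps to a square, and straighten this quadruple. Each point moves a finite distance. So the left side of (b) is infinite, the right side is finite, and the induction continues.

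By saturation there is one sequence satisfying (a), and satisfying (b) for all finite $K$. The $x_k$ may now be distinct in $M$, as may the $y_k$. By (a), the quadruples are squares in $M$ and the intervals $I_k=[x_k,y_k]$ decrease.

We claim that $\cW(x_k,b_k)$ is not orthogonal to $\cW(I_{k-1})$. Otherwise Lemma \ref{L:square} gives $z\in \{y_{k-1}\}^\perp_{x_{k-1}}$ with $b_k=\mu(x_k,b_k,z)$ in $M$. The point $w=\mu(x_{k-1},b_k,z)$ lies in the same complement by convexity, so $w\in Q_K(x_{k-1},y_{k-1})$ for all large finite $K$. But
$$d(b_k,w)\leq Cd(x_{k-1},x_k)+O(1),$$
contradicting (b).

Now fix $p\in I_{N+1}$. The walls of $\cW(x_k,b_k)$ all cut $(I_k)^\perp_p$ by Lemma \ref{L:square}, and by the claim they do not all cut $(I_{k-1})^\perp_p$. These closed sets therefore form a chain with $N+1$ strict inclusions, which is impossible.
\end{proof}

\subsection{Closed sets are translates of standard sets.} We next show that the complement of a standard set is determined by a finite subset of $G$, and so is homogeneous.

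\begin{lemma}\label{L:standard}
Let $X\subseteq G$ be non-empty and $B=\wh X^\perp_o$.
\begin{enumerate}
\item For every $D$ there are a finite $S\subseteq X$ and a $K$ with $P_D(S)\subseteq P_K(X)$.
\item For $D$ large and $S$ as in (1), $B=\wh{P_D(X)}=\wh{P_D(S)}$.
\item The stabilizer of $B$ in $G^*$ acts transitively on $B$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $B=T^\perp_o$ with $T\subseteq X^*$ finite. For each finite $D$, the function $\delta$ is finite on $X^*\times P_D(T)$, hence bounded by a finite $K$. So $P_D(T)\subseteq P_K(X)^*$, and (1) follows by transfer. The set $P_K(X)^*$ maps into $B$, and for large $D$ the set $P_D(T)$ maps onto $B$. This and (1) give (2).

For (3), fix $D$ as in (2) and let $Y=P_D(X)$. Write $(x,y)\parallel (x',y')$ if $(x,y,y',x')$ is a $D$-square. In $M$, being opposite sides of a square is an equivalence relation on ordered pairs, by the description in terms of walls. So there is a $D'$, depending only on $D$, such that pairs related by three steps of $\parallel$ or its reverse span a $D'$-square. Take $S$ and $K$ from (1) for this $D'$.

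Let $b\in Y^*$, and for $s\in S$ choose $c_s$ with $(1,s)\parallel (b,c_s)$. Since $s=o$ in $M$, we have $c_s=b$ in $M$, so $b^{-1}c_s\in G$. By transfer there are $b'\in Y$ and $c_s'\in G$ with $(1,s)\parallel (b',c_s')$ and $(b')^{-1}c_s'=b^{-1}c_s$ for all $s\in S$. Set $g=b(b')^{-1}$. For $z\in Y^*$ and $s\in S$ there is a $z_s$ such that consecutive terms of
$$(1,s),\qquad (b,c_s)=g(b',c_s'),\qquad g(1,s),\qquad g(z,z_s)$$
are related by $\parallel$ or its reverse. Hence $gz\in P_{D'}(S)^*\subseteq P_K(X)^*$, and $gB\subseteq B$. Exchanging $b$ and $b'$ gives $g^{-1}B\subseteq B$. Finally, $go=b$ in $M$.
\end{proof}

If $A$ is closed and standard, then $A^\perp_o$ is standard by (2), so the lemma applies to $A=(A^\perp_o)^\perp_o$. We record two consequences. There are only countably many standard closed sets, by (2). Any translate of one that contains $o$ is a translate by an element of $G$, by (3), and so is again standard.

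\begin{lemma}\label{L:translate}
Every closed set $A$ is a translate of a standard closed set.
\end{lemma}

\begin{proof}
Points are translates of standard closed sets, so by the chain condition there is a maximal such translate $A_0\subseteq A$. Suppose $a\in A\setminus A_0$. Translate so that $\g_{A_0}a=o$. Then $A_0=\wh X_0$ is standard, and $A_0\cap [o,a]=\{o\}$.

Let $Y$ be an internal set with image $A$. Enlarging it, we may assume it contains $X_0^*$ and $J=\mu(1,a,G^*)$. Set $X=Y\cap G$. We claim that $\wh X\subseteq A$. Let $b\in A^\perp_o$. By saturation $\delta(\cdot,b)\leq D$ on $Y$ for some finite $D$. With $S\subseteq X$ as in Lemma \ref{L:standard}(1), we get $b\in P_D(S)^*\subseteq P_K(X)^*$, so $b\in \wh X^\perp_o$. As $A=(A^\perp_o)^\perp_o$, this proves the claim.

Thus $(\wh X^\perp_o)^\perp_o$ is a standard closed set between $A_0$ and $A$, and maximality gives $\wh X\subseteq A_0$. On the other hand, $J$ contains the image of a geodesic from $1$ to $a$. This is a path with steps at most $C$ from a point of finite length to one of infinite length, so $J\cap G$ is infinite. By saturation $J\cap X^*$ has a point of infinite length. It gives a point of $A_0\cap [o,a]$ other than $o$, a contradiction.
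\end{proof}

\subsection{Conclusion of the proof.} It remains to improve countably many orbits to finitely many.

\begin{proof}[Proof of Theorem \ref{T:finite}]
List the standard closed sets as $\wh X_1,\wh X_2,\ldots$. We first claim that, for each standard closed set $A$, the sets $\cl(x,y)$ with $x,y\in A$ lie in finitely many $G^*$-orbits. We induct on the height of $A$, the case of a point being clear.

Let $B=A^\perp_o$. For $q\in (G^*)^4$ with straightening $(u,v,v',u')$, consider the following internal conditions, where $D$ is finite and $\wh X_i$ has smaller height than $A$.
\begin{enumerate}
\item[(a)] $(u,u',\g_Bu',\g_Bu)$ is a $D$-square.
\item[(b)] $\g_Au$ and $\g_Av$ are within $D$ of a common translate of $X_i^*$.
\end{enumerate}
By \eqref{E:perp}, (a) holds for some $D$ exactly when $\cW(u,u')\perp \cW(A)$. If that fails, then, since $\cW(u,u')\perp \cW(\g_Au,\g_Av)$, Lemmas \ref{L:small} and \ref{L:translate} show that (b) holds for some $D$ and $i$. So these countably many conditions cover $(G^*)^4$, and finitely many of them suffice.

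Now let $x,y\in A$ with $\cl(x,y)\neq A$. There is a square $q=(x,y,c,b)$ with $b\notin A^\perp_x$. It satisfies no instance of (a), so $x$ and $y$ lie in a translate of one of finitely many $\wh X_i$ of smaller height. The claim follows by induction.

Take $A=M$. Since $\{y\}^\perp_x=\cl(x,y)^\perp_x$ and stabilizers are transitive, the sets $\{y\}^\perp_x$ lie in finitely many orbits. Next fix $i$ and $j$. By Lemmas \ref{L:closed} and \ref{L:translate}, each $g\in G^*$ satisfies, for some $k$ and some finite $r$, the internal condition
\begin{equation}\label{E:wedge}
\g_{X_i}(gX_j^*) \text{ is within Hausdorff distance } r \text{ of a translate of } X_k^*.
\end{equation}
By saturation, one $r$ and finitely many $k$ suffice. So the non-empty pairwise intersections of closed sets from finitely many orbits again lie in finitely many orbits. Every closed set is an intersection of at most $N$ sets $\{y\}^\perp_x$, so there are finitely many orbits in all. The other assertions follow from Lemmas \ref{L:standard} and \ref{L:translate}.
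\end{proof}

\section{Hierarchical hyperbolicity}\label{S:HHG}

We now build the HHG structure required for Theorem \ref{T:main1}.

\subsection{Factors.} Take $X_1,\ldots,X_m$ from Theorem \ref{T:finite}. A factor is a set $F=gX_i$ with $g\in G$, where we remember the pair $(g,i)$. We put $\g_F=g\circ \g_{X_i}\circ g^{-1}$, and let $\cF$ be the set of factors. Each $F\in \cF^*$ has an image $\ol F=g\wh X_i$ in $M$, and these images are exactly the closed sets. By transfer, each standard closed set is $\ol F$ for some $F\in \cF$. The height of $\ol F$ depends only on $i$, and we call it the height of $F$.

By \eqref{E:wedge}, there is an $r$ such that for all $F,F'\in \cF$ the set $\g_F(F')$ is within Hausdorff distance $r$ of a factor. We choose one and call it $F\wedge F'$. Write $F\sqsubseteq F'$ if $F$ lies in a finite neighborhood of $F'$, and $F\perp F'$ if $\cW(\ol F)\perp \cW(\ol{F'})$. These are relations on $\cF$, and we must identify their extensions to $\cF^*$.

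\begin{lemma}\label{L:transfer}
For $F,F'\in \cF^*$, we have $F\sqsubseteq F'$ if and only if $\cW(\ol F)\subseteq \cW(\ol{F'})$, and $F\perp F'$ if and only if $\cW(\ol F)\perp \cW(\ol{F'})$.
\end{lemma}

\begin{proof}
For $F,F'\in \cF$ both images contain $o$, so $\ol{F\wedge F'}=\ol F\cap \ol{F'}$. Thus $F\sqsubseteq F'$ exactly when $F\wedge F'$ and $F$ have the same height. This criterion transfers to $\cF^*$, where it says that $\g_{\ol F}(\ol{F'})=\ol F$, or equivalently that $\cW(\ol F)\subseteq \cW(\ol{F'})$.

Choose a factor $X_i^\perp$ with image $(\wh X_i)^\perp_o$, and set $(gX_i)^\perp=gX_i^\perp$. By \eqref{E:perp} and the first part, $\cW(\ol F)\perp \cW(\ol{F'})$ is equivalent to $F'\sqsubseteq F^\perp$, both in $\cF$ and in $\cF^*$. This gives the second part.
\end{proof}

\subsection{The axioms.} We verify \cite[Definitions 1.1 and 1.21]{BHS19}. To obtain a uniform constant, we show that the relevant quantity is finite for all choices of points and domains in the ultrapower.

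\head{Domains, nesting, and finite complexity.} Let $\mfS$ be the set of unbounded factors modulo finite Hausdorff distance, with the relations $\sqsubseteq$ and $\perp$. We write $\sqsubset$ for proper nesting. The factors with image $M$ form the unique maximal domain, and chains are bounded in terms of $N$.

For $U\in \mfS^*$, the set $\cW(U)=\cW(\ol F)$ does not depend on $F\in U$. We call the sets $\ol F$ copies of $U$. By Lemma \ref{L:transfer}, they are all the closed sets with exactly these walls. If $V\sqsubseteq U$, then every copy $A$ of $U$ contains a copy of $V$, namely the image of any copy under $\g_A$.

\head{Projections.} Let $\cC U$ be the graph with vertex set $G$ and with
\begin{enumerate}
\item[(i)] the edges of the Cayley graph,
\item[(ii)] an edge from $x$ to $\g_Fx$ for each $x\in G$ and $F\in U$, and
\item[(iii)] an edge between any two points of a factor $F'$ with $U\not\sqsubseteq F'$.
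\end{enumerate}
Let $\pi_U$ be the identity on $G$, which is Lipschitz and coarsely surjective. We write $d_U$ for distance in $\cC U$.

Let $A$ be a copy of $U\in \mfS^*$. Call a pair $x,y\in M$ $U$-small if $\g_Ax$ and $\g_Ay$ lie in a proper closed subset of $A$. By Lemma \ref{L:small}, this is equivalent to the following.
\begin{equation}\label{E:small}
\text{Some } \cW(u,v) \text{ is orthogonal to } \cW(x,y)\cap \cW(U) \text{ but not to } \cW(U).
\end{equation}
If $x,y$ is $U$-small, then $d_U(x,y)$ is finite: one uses two edges of type (ii), one of type (iii), and finitely many of type (i). Conversely, the endpoints of any edge are $U$-small. For types (i) and (ii) their gates agree, and for type (iii) their gates lie in $\g_A(\ol{F'})\neq A$.

\head{Hyperbolicity.} We use the following criterion \cite[Proposition 3.1]{Bow14}. Suppose each pair of vertices $x,y$ of a graph lies in a connected subgraph $L(x,y)$. Suppose that $L(x,y)$ has uniformly bounded diameter when $x,y$ are equal or adjacent, and always lies in a uniform neighborhood of $L(x,z)\cup L(z,y)$. Then the graph is uniformly hyperbolic, and $L(x,y)$ is uniformly Hausdorff close to any geodesic from $x$ to $y$.

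Let $L(x,y)$ be spanned by a large fixed word metric neighborhood of $\mu(x,y,G)$. This is connected, and in $M$ it becomes $[x,y]$. The first condition holds because, by \eqref{E:small}, any two points of $[x,y]$ are $U$-small if $x,y$ is. For the second, let $w\in [x,y]$ and set
$$a=\mu(x,z,w)\in [x,z],\qquad b=\mu(y,z,w)\in [z,y].$$
Then $(w,a,\mu(x,y,z),b)$ is a square, so $\cW(w,a)\perp \cW(w,b)$. If $\cW(w,b)$ is disjoint from $\cW(U)$, then $w,b$ is $U$-small. Otherwise it is not orthogonal to $\cW(U)$, and $w,a$ is $U$-small. So the criterion applies.

\head{Orthogonality.} By Lemma \ref{L:transfer}, $\perp$ is symmetric, passes to nested domains, and never relates a nested pair. For containers, suppose $U\sqsubseteq T$. Take copies $B\subseteq A$ of $U$ and $T$, and $p\in B$. The closed set $A\cap B^\perp_p$ is cut by no wall of $U$. By \eqref{E:perp}, it is cut by all walls of every $V\sqsubseteq T$ with $V\perp U$. If there is such a $V$, this set is a copy of the required container. Iterating also shows that there are at most $N$ pairwise orthogonal domains.

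\head{Relative projections.} If $V\sqsubset U$ or $V$ is transverse to $U$, let $\rho^V_U\subseteq \cC U$ be the union of the factors in $V$. We check that it is uniformly bounded. Each of these factors has diameter $1$. If $B$ and $B'$ are copies of $V$ and $x,y\in B$, then $(x,y,\g_{B'}y,\g_{B'}x)$ is a square, so $\cW(x,\g_{B'}x)\perp \cW(V)$. As $V\not\perp U$, the pair $x,\g_{B'}x$ is $U$-small.

If $V\sqsubset U$, let $\rho^U_V$ send each vertex of $\cC U$ to the same vertex of $\cC V$, and each interior point of an edge to the two endpoints.

\head{Consistency.} The inequality for nested domains is trivial, since $\rho^U_V\pi_U=\pi_V$. If $V\sqsubseteq U$, then $\rho^V_T$ and $\rho^U_T$ are close whenever both are defined, since a copy of $U$ contains a copy of $V$.

Let $U$ and $V$ be transverse, with copies $A$ and $B$, and let $x\in M$. Set $a=\g_Ax$ and $b=\g_Bx$. We must show that $d_U(x,b)$ or $d_V(x,a)$ is finite. The sets
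$$\cW(a,\g_Ab)=\cW(x,b)\cap \cW(U) \quad\text{and}\quad \cW(b,\g_Ba)=\cW(x,a)\cap \cW(V)$$
are orthogonal, because $x,a,b,\g_Ab$ lie in the four quadrants of any wall from the first and any wall from the second. If the second set is not orthogonal to $\cW(U)$, then $x,b$ is $U$-small. If it is, then $x,a$ is $V$-small, since $\cW(U)\not\perp \cW(V)$.

\head{Bounded geodesic image.} Let $V\sqsubset U$, let $B$ be a copy of $V$, and suppose $d_V(x,y)$ is infinite. Then $x'=\g_Bx$ and $y'=\g_By$ are distinct in $M$. With $z=\mu(x,y,x')$, the quadruple $(x',y',\mu(x,y,y'),z)$ is a square. So $\cW(x',z)$ is orthogonal to the non-empty subset $\cW(x',y')$ of $\cW(U)$, and $x',z$ is $U$-small. Hence there is an $E$ such that $d_V(x,y)>E$ forces $L(x,y)$, and so every geodesic from $x$ to $y$ in $\cC U$, to come within $E$ of $\rho^V_U$. This gives the axiom.

\head{Large links.} Let $x=x_0,\ldots,x_n=y$ be a geodesic in $\cC U$, and fix $F\in U$. If its $i$-th edge has type (iii), given by $F'$, and $F\wedge F'$ is unbounded, let $T_i\sqsubset U$ be the class of $F\wedge F'$. Then $\rho^{T_i}_U$ is uniformly close to $x_i$.

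Suppose $T\sqsubset U$ is nested in no $T_i$. We must bound $d_T(x,y)$. Each $d_T(x_{i-1},x_i)$ is uniformly bounded. For type (ii) this is because $\cW(T)\subseteq \cW(U)$, and for type (iii) it is because $T\not\sqsubseteq F'$. By bounded geodesic image, the parts of the geodesic before its first and after its last visit to the $E$-neighborhood of $\rho^T_U$ contribute a bounded amount. The remaining part has boundedly many edges.

\head{Partial realization.} Let $V_1,\ldots,V_k\in \mfS^*$ be pairwise orthogonal and $p_1,\ldots,p_k\in M$. It suffices to find $x$ that lies in a copy of each $V_j$ and is separated from $p_j$ by no wall of $V_j$. We show by induction on $k$ that $x$ can be found in any closed set $Z$ that is cut by all the walls of all the $V_j$.

Take a copy $A\subseteq Z$ of $V_1$, and set $q=\g_Ap_1$ and $B=A^\perp_q$. By \eqref{E:perp} and induction, some $x\in Z\cap B$ works for $V_2,\ldots,V_k$. No wall of $V_1$ separates $x$ from $q$, or $q$ from $p_1$. Also $x$ lies in $B^\perp_x$, which has the same walls as $B^\perp_q=A$.

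\head{Uniqueness.} Let $x\neq y$ in $M$. Choose a closed set $A$ of least height that is cut by a wall of $\cW(x,y)$. It is a copy of some $U$. If $d_U(x,y)$ were finite, then $\g_Ax$ and $\g_Ay$ would be joined by a finite sequence in which consecutive points lie in a proper closed subset of $A$. The wall would cut one of these subsets, a contradiction. So $d_U(x,y)$ is infinite.

\head{Conclusion.} Left multiplication preserves all of this data, and there are at most $m$ orbits of domains. So $(G,\mfS)$ is an HHG. The point $\mu(x,y,z)$ lies in each of $L(x,y)$, $L(y,z)$, and $L(x,z)$, so it is uniformly close to a center of the triangle in every $\cC U$. Thus the structure induces $\mu$.

\section{Hierarchically hyperbolic groups have bounded ladders}\label{S:necessary}

Let $(G,\mfS)$ be an HHG with induced median $\mu$. As usual we take the structure to be exactly equivariant, with coarsely surjective projections \cite[Section 2]{PS}. We translate ladders into configurations of domains, and then bound those.

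\subsection{Squares and orthogonal domains.} For $a\in M$, let $R(a)$ be the set of $U\in \mfS^*$ with $d_U(1,a)$ infinite. By the uniqueness axiom, $z\in [x,y]$ exactly when, for every $U\in \mfS^*$, the point $\pi_Uz$ is at finite distance from a geodesic joining $\pi_Ux$ to $\pi_Uy$.

\begin{lemma}\label{L:domains}
We have $b\in \{a\}^\perp_o$ if and only if $U\perp V$ for all $U\in R(a)$ and $V\in R(b)$.
\end{lemma}

\begin{proof}
Let $(o,a,c,b)$ be a square. In each $\cC U$, the unordered pairs $\{a,b\}$ and $\{o,c\}$ agree up to finite distance, since each lies near a geodesic joining the other. So for $U\in R(a)$ the vertices project to two infinitely distant clusters $\{o,b\}$ and $\{a,c\}$. For $V\in R(b)$ the clusters are $\{o,a\}$ and $\{b,c\}$. In particular $U\neq V$.

If $U$ and $V$ were transverse, some vertex would be infinitely far from both $\rho^V_U$ and $\rho^U_V$, contradicting consistency. If $V\sqsubset U$, one cluster in $\cC U$ would be infinitely far from $\rho^V_U$ while having infinite diameter in $\cC V$, contradicting bounded geodesic image. The case $U\sqsubset V$ is symmetric, so $U\perp V$.

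For the converse, saturation gives a finite $K$ such that $U\perp V$ whenever $d_U(1,a)>K$ and $d_V(1,b)>K$. Set $c_U=\pi_Ua$ if $d_U(1,a)>K$, and $c_U=\pi_Ub$ otherwise. On any two non-orthogonal domains, this tuple either agrees with the projections of $b$, or is within a fixed finite distance of those of $a$. So it is consistent, with a finite constant. The Realization Theorem \cite[Theorem 3.1]{BHS19} gives $c\in G^*$ with each $\pi_Uc$ at finite distance from $c_U$. In each $\cC U$ the points $o,a,c,b$ pair off in one of the two ways above, so they form a square.
\end{proof}

\subsection{Chains of orthogonal complements.} Call $U$ unbounded if $\cC U$ is. We use the following result \cite[Section 5]{PS}.

\begin{theorem}[Petyt--Spriano]\label{T:PS}
For every subgroup $L\leq G$ there is a finite $L$-invariant set of pairwise orthogonal domains $T$ with $\pi_T(L)$ unbounded, such that every $U$ with $\pi_U(L)$ unbounded is nested in one of them.
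\end{theorem}

For a finite set $\cV$ of unbounded domains, let $O(\cV)$ be the set of unbounded domains orthogonal to every element of $\cV$.

\begin{lemma}\label{L:maximal}
The maximal elements of $O(\cV)$ are pairwise orthogonal.
\end{lemma}

\begin{proof}
Let $L$ be the subgroup fixing each $V\in \cV$, and let $U\in O(\cV)$. We first show that $\pi_U(L)$ is unbounded. Choose a non-empty finite set $Z\subseteq G$ whose projection to each $V\in \cV$ is very large compared to the constants of the structure. For $g\in G$ and $z\in Z$, the product region of $U$ \cite[Construction 5.10]{BHS19} contains a point $\phi(g,z)$ whose projection to $\cC T$ is uniformly close to $\pi_Tg$ if $T\sqsubseteq U$, to $\pi_Tz$ if $T\perp U$, and to $\rho^U_T$ otherwise.

By uniqueness, the diameter of $\phi(g,Z)$ is bounded independently of $g$. This set still has large projection to each $V\in \cV$. By the Distance Formula \cite[Theorem 4.5]{BHS19}, a given finite set has large projection to only finitely many domains. So, as $g$ varies, the tuples
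$$\big((\phi(g,z))_{z\in Z},\,(V)_{V\in \cV}\big)$$
lie in finitely many $G$-orbits, and the points $\phi(g,z)$ lie in finitely many $L$-orbits. These points have unbounded projection to $\cC U$, and hence so does $L$.

Thus $U\sqsubseteq T$ for some $T$ from Theorem \ref{T:PS}, and it suffices to show that $T\in O(\cV)$. Let $V\in \cV$. We cannot have $T\sqsubseteq V$, since $U\perp V$. If $V\sqsubset T$ or $V$ is transverse to $T$, then a finite index subgroup of $L$ fixes $T$ and preserves the bounded set $\rho^V_T$. Then $\pi_T(L)$ would be bounded. So $T\perp V$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main1}]
One direction was proved in Section \ref{S:HHG}. For the other, consider a ladder of length $n$ in $M$. Lemma \ref{L:domains} gives $U_i\in R(a_i)$ and $V_i\in R(b_i)$ with $U_i\not\perp V_i$, and with $U_i\perp V_j$ for $i<j$. There are finitely many orbits of domains, so bounded domains are uniformly bounded. By transfer we may therefore take the $U_i$ and $V_i$ to be unbounded domains in $\mfS$. The sets $O_i=O(\{V_i,\ldots,V_n\})$ then increase strictly, as $U_i\in O_{i+1}\setminus O_i$.

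Let $c$ bound the size of nested chains and of pairwise orthogonal sets. Give $U$ the weight $(c+1)^\ell$, where $\ell$ is the size of the longest chain descending from $U$, and give $O_i$ the total weight of its maximal elements. A pairwise orthogonal set of domains properly nested in $T$ weighs less than $T$. So by Lemma \ref{L:maximal} the weights of the $O_i$ increase strictly. They are at most $c(c+1)^c$, so $n$ is bounded, and Lemma \ref{L:chain} applies.
\end{proof}

\section{Submedian subgroups are semisimple}\label{S:subgroups}

Let $H$ be a submedian subgroup of an HHG $G$, so $\wh H$ is a subalgebra of $M$. By Theorem \ref{T:main1}, Sections \ref{S:finite} and \ref{S:HHG} apply to $G$. In this section we prove Theorems \ref{T:ss} and \ref{T:main2}.

\subsection{Undistortion.} The first step adapts Fioravanti's argument for cubulated groups \cite{Fio}, which extends arguments of Cooper and Paulin.

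\begin{proposition}\label{P:undistorted}
$H$ is finitely generated and undistorted.
\end{proposition}

\begin{proof}
We first show that strictly between any two distinct points of $\wh H$ there is a third. Translating, let the points be $o$ and $y\in H^*$. As in the proof of Lemma \ref{L:translate}, $\mu(1,y,G^*)$ contains elements $q\in G$ of arbitrarily large length. For each of them, transfer gives $h\in H$ with $q\in \mu(1,h,G)$. Let $w=\mu(1,h,y)$. The identity $[o,h]\cap [o,y]=[o,\mu(o,h,y)]$ holds throughout $M$, so $q$ is between $1$ and $w$ up to a uniform error. Thus $C|w|\geq |q|$ up to a uniform constant. Also $|w|$ is finite, so $w$ is infinitely far from $y$. By saturation there is $h\in H^*$ with $\mu(1,h,y)$ infinitely far from both $1$ and $y$, as required.

Now let $x,y\in H$. By \cite[Theorem 2.1]{BHS21}, the hull of $\{x,y\}$ is uniformly quasimedian quasi-isometric to a CAT(0) cube complex, of dimension at most some $\nu$ depending only on $G$. So there are an interval $I=[\bar x,\bar y]$ in its vertex set and a uniform quasimedian quasi-isometric embedding $\Phi:I\to G$ that sends $\bar x,\bar y$ close to $x,y$, with image uniformly Hausdorff close to $\mu(x,y,G)$. The operations $\mu(\bar x,\cdot,\cdot)$ and $\mu(\bar y,\cdot,\cdot)$ make $I$ a sublattice of $\bZ^\nu$ \cite[Theorem 1.14]{BCGNW}.

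Let $Z_0\subseteq I$ be the set of vertices mapping within a large uniform distance of $H$. Then $Z_0$ contains $\bar x$ and $\bar y$, and $\mu(x,y,H)$ is uniformly close to $\Phi(Z_0)$. Let $Z$ be the sublattice generated by $Z_0$. Each of its elements is a join of at most $\nu$ meets of at most $\nu$ elements of $Z_0$, so $\Phi(Z)$ is uniformly close to $H$. Take a maximal chain $\bar x=z_0<\cdots<z_k=\bar y$ in $Z$.

The steps of this chain are uniformly bounded. Otherwise, in the ultrapower, some $\Phi(z_i)$ and $\Phi(z_{i+1})$ are distinct points of $\wh H\cap [x,y]$. A point of $\wh H$ strictly between them equals $\Phi(z)$ in $M$ for some $z\in Z_0$. Then $\mu(z_i,z_{i+1},z)\in Z$ is strictly between $z_i$ and $z_{i+1}$, contradicting maximality. So $x$ and $y$ are joined by a sequence in $H$ with uniformly bounded steps, and the number of steps is at most linear in $d(x,y)$.
\end{proof}

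Moving $\mu(x,y,z)$ equivariantly to a nearest point of $H$ now makes $H$ a coarse median group. Its median algebra is $\wh H$, which has finite rank because $M$ does.

\subsection{Halfspaces are deep.} For $X\subseteq G$, let $\Gamma_r(X)$ be the set of $g\in G$ such that $gX$ is within Hausdorff distance $r$ of $X$. The stabilizer of $\wh X$ is the union of the $\Gamma_r(X)^*$. If it is transitive on $\wh X$, then the $r$-neighborhoods of the $\Gamma_r(X)^*$ cover $X^*$, so by saturation
\begin{equation}\label{E:Gamma}
\wh X=\wh{\Gamma_r(X)} \quad\text{for some finite } r.
\end{equation}

The next lemma is a coarse form of the skewering argument for cube complexes \cite{CS}. In its statement and proof we work in $H$, with its own word metric and median.

\begin{lemma}\label{L:deep}
Let $\Lambda\subseteq H$ be such that $\wh\Lambda$ is convex in $\wh H$ and has a transitive stabilizer in $H^*$. Let $x\neq y$ be points of $\wh\Lambda$. Then for every $n\in \bN^*$ there is $\lambda\in \Lambda^*$ such that $\mu(x,y,z)\neq x$ in $\wh H$ for all $z\in H^*$ with $d(z,\lambda)\leq n$.
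\end{lemma}

\begin{proof}
The interval $[x,y]$ is a distributive lattice with least element $x$, and we may replace $x,y$ with any $x'<y'$ in it. Choose these so that $[x',y']$ has least rank. If $u,v\in [x',y']$ were incomparable, then $[u\wedge v,u\vee v]$ would be the product of $[u\wedge v,u]$ and $[u\wedge v,v]$, and these would have smaller rank. So we may assume $[x,y]$ is totally ordered.

Take $r$ as in \eqref{E:Gamma} for $\Lambda\subseteq H$. The set $J=\mu(x,y,H^*)$ lies in a finite neighborhood of $\Gamma_r(\Lambda)^*$. For $i\geq 1$ choose $p_i\in J$ at distance $2^{-i}d(x,y)+O(1)$ from $x$, and $g_i\in \Gamma_r(\Lambda)^*$ uniformly close to $p_i$. Given a large finite $k$, choose $q_i\in \mu(p_i,y,H^*)$ with $k\leq d(p_i,q_i)\leq k+C$. The pairs $g_i^{-1}(p_i,q_i)$ take finitely many values, so two of them agree. This gives $g\in \Gamma_{2r}(\Lambda)^*$ and points $p,q$ with
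$$p,gp\in J,\qquad q\in \mu(p,y,H^*),\qquad gq\in \mu(gp,y,H^*),$$
$$d(p,q)\geq k,\qquad d(p,gp)\geq k\,d(p,q).$$
By saturation we can arrange this for all finite $k$ at once. Then $[p,q]$ and $[gp,gq]$ are non-trivial and disjoint. Exchanging them and inverting $g$ if necessary, we have $p<q<gp<gq$ in $[x,y]$.

Let $\Omega$ be the internal set of $z\in H^*$ such that $\mu(p,q,z)$ is closer to $q$ than to $p$. For $z\in \Omega$ we have $\mu(x,y,z)>p\geq x$. Similarly, if $z$ is at finite distance from $g\Omega$, then $\mu(x,y,z)>gp>q$, so $\mu(p,q,z)=q$ in $\wh H$ and $z\in \Omega$. In particular, $\Omega$ contains the $(2r+1)$-neighborhood of $g\Omega$.

Some point of $\Lambda^*$ is at finite distance from $q$, and so lies in $\Omega$. If $\Omega$ contains the ball of radius $n$ about $\lambda\in \Lambda^*$, then it contains the ball of radius $n+2r+1$ about $g\lambda$. It therefore contains a ball of radius $n+1$ about a point of $\Lambda^*$. Induction transfers to $\bN^*$, so we get such balls of every radius.
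\end{proof}

\subsection{Completing squares.} We return to $M$.

\begin{lemma}\label{L:intersection}
Let $B$ be a closed set containing $o$. Then $\wh H\cap B=\wh\Lambda$ for some $\Lambda\subseteq H$, and the stabilizer of $B$ in $H^*$ acts transitively on $\wh\Lambda$.
\end{lemma}

\begin{proof}
By Theorem \ref{T:finite} and \eqref{E:Gamma}, $B=\wh Y=\wh{\Gamma_r(Y)}$ for some $Y$ and $r$. Set $\Lambda=H\cap \Gamma_{2r}(Y)$. Elements of $\Lambda^*$ stabilize $B$, so $\wh\Lambda\subseteq \wh H\cap B$. If $h\in H^*$ maps into $B$, then $h=\gamma s$ with $\gamma\in \Gamma_r(Y)^*$ and $s\in G$. By transfer, $h_0=\gamma_0s$ for some $h_0\in H$ and $\gamma_0\in \Gamma_r(Y)$. Then $hh_0^{-1}=\gamma\gamma_0^{-1}$ lies in $\Lambda^*$ and sends $o$ to $h$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:ss}]
By saturation and translation, it suffices to show that if $(o,a,c,b)$ is a square in $M$ with $a,b\in \wh H$, then $c\in \wh H$. Let $B=\{a\}^\perp_o$ and $A=B^\perp_o$, so $a\in A$, $b\in B$, and $B=A^\perp_o$. Write $B=\ol F$ for a factor $F$, and $\wh H\cap B=\wh\Lambda$. By Lemma \ref{L:intersection} applied to $A$, there is $g\in H^*$ with $gA=A$ and $go=a$. Then $gB=A^\perp_a$ has the same walls as $B$, so $F\sqsubseteq gF$ by Lemma \ref{L:transfer}.

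For $h\in H$ with $F\sqsubseteq hF$ we have $\wh\Lambda\subseteq \wh H\cap hB=h\wh\Lambda$, so $\Lambda$ lies in a finite neighborhood of $h\Lambda$. By transfer, $\Lambda^*$ lies in the $n$-neighborhood of $g\Lambda^*$ in $H^*$, for some possibly infinite $n\in \bN^*$.

The set $Q=\mu(o,b,g\wh\Lambda)\subseteq \wh\Lambda$ is internal and convex in $\wh H$. Let $u$ be the gate of $b$ in $Q$, given by Lemma \ref{L:gate} for $H$. For every $z\in g\wh\Lambda$ we have
$$\mu(u,b,z)=\mu(u,b,\mu(o,b,z))=u.$$
Every ball of radius $n$ about a point of $\Lambda^*$ contains such a $z$, so Lemma \ref{L:deep} forces $u=b$. Thus $b\in [o,z]$ for some $z\in \wh H\cap gB$.

We check that $c=\mu(a,b,z)$, which finishes the proof. A wall of $\cW(o,a)$ does not cut $gB$, so it has $z$ on the side of $a$ and $c$. A wall of $\cW(o,b)$ has $z$ on the side of $b$ and $c$. Any other wall has $a$, $b$, and $c$ on one side.
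\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main2}]
By Proposition \ref{P:undistorted}, $H$ is an undistorted coarse median group with median algebra $\wh H$. By Theorem \ref{T:ss}, two points of $\wh H$ span a square at $o$ in $\wh H$ if and only if they do so in $M$. So every ladder in $\wh H$ is a ladder in $M$. By Lemma \ref{L:chain} the group $H$ has bounded ladders, and Theorem \ref{T:main1} gives the result.
\end{proof}

\section{The proof of Corollary \ref{C:examples} and open questions}

\subsection{Sources of submedian subgroups.} For fixed subgroups, the argument below appears in \cite{Fio}.

\begin{proof}[Proof of Corollary \ref{C:examples}]
The image of a quasimedian homomorphism is clearly submedian. Suppose $H$ is the subgroup on which quasimedian homomorphisms $\phi$ and $\psi$ agree. For $w\in \mu(H^3)$, the element $\phi(w)^{-1}\psi(w)$ has bounded length, so it takes finitely many values. If $w$ and $w'$ give the same value then $w'w^{-1}\in H$. So $\mu(H^3)$ lies in finitely many cosets $Hw$, and $H$ is submedian. Intersections are submedian because, for any subgroups $H$ and $H'$, the intersection of finite neighborhoods of $H$ and $H'$ lies in a finite neighborhood of $H\cap H'$. In each case Theorem \ref{T:main2} applies.

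Finally, a quasimedian quasi-isometry induces an isomorphism of the associated median algebras. So it preserves condition (3) of Lemma \ref{L:chain}, and Theorem \ref{T:main1} applies.
\end{proof}

\subsection{Open questions.} Our ladders need not have the shape of Example \ref{E:staircase}, since neither the $a_i$ nor the $b_i$ are required to lie in order along an interval.

\begin{question}
Does Theorem \ref{T:main1} remain true if one only bounds the ladders in which both sequences are monotone?
\end{question}

The proof of Theorem \ref{T:finite} relies on the group action and on the finiteness of balls.

\begin{question}
Is there a similar description of hierarchically hyperbolic spaces among all coarse median spaces of finite rank?
\end{question}

\end{document}
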